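\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
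\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ov}[1]{\overline{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The cone of local cohomology tables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13D45, Secondary: 13D02, 14F06, 20C08}
\keywords{Local cohomology tables, Boij--S\"oderberg theory, supernatural bundles, Hecke algebras}

\begin{document}

\begin{abstract}
We determine the cone of local cohomology tables of all finitely generated graded modules over a polynomial ring, in any number of variables and over any field. We give a complete list of defining inequalities, find the extremal rays, and prove that every table has a canonical decomposition along them, possibly infinite, with rational coefficients. This answers a question of Erman, previously settled in dimension at most two by De Stefani and Smirnov, for modules of large E-depth by Caviglia and De Stefani, and in part for sequentially almost Cohen--Macaulay modules by Meng. As an application, we characterize up to multiples the cohomology tables of coherent sheaves on projective space.
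\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be any field, let $S=\kk[x_1,\ldots,x_n]$ have its standard grading, and put $\m=(x_1,\ldots,x_n)$. The local cohomology table $[H^\bullet_\m(M)]$ of a finitely generated graded $S$-module $M$ is the matrix with entries $h^i_j=\dim_\kk H^i_\m(M)_j$, for $0\leq i\leq n$ and $j\in\ZZ$. These tables span a convex cone
\[
\cC=\QQ_{\geq 0}\cdot\{[H^\bullet_\m(M)]\}.
\]
By analogy with Boij--S\"oderberg theory \cite{BS,ES09}, Erman asked for its extremal rays and its supporting hyperplanes (see \cite{DSS,CDS}).

Answers are known for special classes of modules. De Stefani and Smirnov \cite{DSS} treated modules of dimension at most two. Caviglia and De Stefani \cite{CDS} extended this to modules of E-depth at least $n-2$, meaning that each $\Ext^i_S(M,S)$ has depth at least $\min\{n-2,n-i\}$. They showed that the corresponding cone is spanned by the tables of shifts of the modules $\kk[x_1,\ldots,x_i]$ and $(x_1,x_2)^mS$, and they found its defining inequalities. Meng \cite{Meng} found generators and extremal rays for the cone of sequentially almost Cohen--Macaulay modules, and proved that $\cC$ is not generated by its extremal rays when $n\geq 3$. To our knowledge, $\cC$ itself has not been described for any $n\geq 3$.

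We describe it for all $n$, with no hypothesis on the modules. Let $\TT$ be the space of rational matrices $(h^i_j)$, $0\leq i\leq n$, $j\in\ZZ$, whose $i$-th row vanishes for $j\gg0$ and agrees with a polynomial of degree less than $i$ for $j\ll 0$. By local duality, $\cC\subseteq\TT$.

\begin{theoremx}[see Theorem \ref{main}]\label{A}
A matrix $h\in\TT$ belongs to $\cC$ if and only if its entries are non-negative and
\begin{equation}\label{ineq}
\sum_{l=0}^n\ \sum_{i>t_l}\ \frac{(-1)^{i-l}\,h^i_{d_l}}{\prod_{k\neq l}|d_l-d_k|}\ \geq\ 0,
\qquad\text{where }\ t_l=\begin{cases} l+1&\text{if } l<c,\\ l&\text{if } l=c,\\ l-1&\text{if } l>c,\end{cases}
\end{equation}
for all integers $0\leq c<n$ and $d_0>\cdots>d_n$. In particular, $\cC$ does not depend on $\kk$.
\end{theoremx}

We do not claim that this list is irredundant. In Section \ref{sec pure} we show that the inequalities are necessary. We also attach a \emph{pure table} $\pi^z$ to each sequence of integers $z=(z_0\geq z_1>\cdots>z_s)$ with $s<n$. It comes from the sections, in degrees above $z_0$, of a supernatural sheaf with roots $z_1,\ldots,z_s$. In Section \ref{sec series} we adapt the greedy algorithm of Eisenbud and Schreyer \cite{ES10} to expand any solution of the inequalities in pure tables.

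\begin{theoremx}[see Theorem \ref{main} and Corollary \ref{rays}]
The extremal rays of $\cC$ are those spanned by the tables $[H^\bullet_\m(\kk(-j))]$ and $\pi^z$. For every finitely generated graded module $M$ there is a unique expression
\[
[H^\bullet_\m(M)]=\sum_j h^0_j\,[H^\bullet_\m(\kk(-j))]+\sum_{z\in Z}\alpha_z\pi^z
\]
in which $Z$ is a chain, possibly infinite, and all $\alpha_z>0$. The $\alpha_z$ are rational. Moreover, $[H^\bullet_\m(M)]$ is a finite positive rational combination of extremal tables and of explicit \emph{tail tables} belonging to $\cC$.
\end{theoremx}

The main difficulty in Theorem \ref{A} is sufficiency, since an infinite series cannot be realized by a direct sum. We show in Section \ref{sec tails} that the infinite part of a series can be removed one row at a time by subtracting tail tables, and we construct modules having these tables. The construction uses part of the supernatural resolution of the diagonal of Erman and Sam \cite{ErS}, which was built from Schur functors in characteristic zero. In Section \ref{sec Hecke} we obtain what we need in every characteristic, by replacing symmetric groups with Hecke algebras at a transcendental parameter.

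Eisenbud and Schreyer \cite{ES10} proved that the cohomology table of a coherent sheaf is a series of supernatural tables along a unique chain, with positive real coefficients. They asked whether the coefficients are rational, and whether a sheaf must be torsion-free if only vector bundles occur. Anghel and Chindea \cite{AC} answered the second question on $\PP^2$. Erman and Sam \cite[Section 1]{ErSQ} asked which series come from sheaves. In Section \ref{sec cone} we answer all three questions.

\begin{theoremx}[see Theorem \ref{sheaves}]
A convergent series of supernatural tables with positive coefficients is a rational multiple of the cohomology table of a coherent sheaf if and only if its entries are rational, its rows of positive index vanish in large degrees, and each row is polynomial in very negative degrees. In the Eisenbud--Schreyer decomposition of a sheaf $\cF$ all coefficients are rational, and the dimensions of the supernatural sheaves that occur are exactly those of the associated subvarieties of $\cF$.
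\end{theoremx}

\section{Pure tables: definitions and basic properties}\label{sec pure}

The table of $M$ is the sum of the tables of $H^0_\m(M)$ and $M/H^0_\m(M)$, and row $0$ does not occur in (\ref{ineq}). Until Section \ref{sec cone} we therefore omit it: a \emph{table} is a real matrix $h=(h^i_j)$ with $1\leq i\leq n$ and $j\in\ZZ$. We write $\dim h$ for the largest index of a non-zero row.

\begin{definition}
For $t\geq0$ let $\sigma_t(h;j)=\sum_{i>t}(-1)^{i-1}h^i_j$. We call $h$ \emph{tame} if $h^i_j=0$ for $j\gg0$, if $h^i_j=O(|j|^{i-1})$ as $j\to-\infty$, and if $\sigma_0(h;j)$ agrees with a polynomial $P_h(j)$ for $j\ll0$. In this case we set $\chi_t(h;j)=P_h(j)-\sigma_t(h;j)$.
\end{definition}

For a non-zero tame table we have $\deg P_h<\dim h$ and $\chi_0(h;j)=0$ for $j\ll 0$. Moreover,
\begin{equation}\label{chi}
\chi_t(h;j)=\chi_0(h;j)+\sum_{i=1}^t(-1)^{i-1}h^i_j .
\end{equation}
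If $h$ is the table of a module $M$ with $H^0_\m(M)=0$, then $P_h$ is the Hilbert polynomial of $M$ and $\chi_0(h;j)=\dim M_j$, by the Grothendieck--Serre formula.

\begin{definition}
A \emph{root sequence} of length $s$, with $0\leq s<n$, is a sequence of integers $z=(z_0\geq z_1>\cdots>z_s)$. We set $z_t=-\infty$ for $t>s$, and order root sequences termwise. Let $P_z(x)=\prod_{t=1}^s(x-z_t)$. The \emph{pure table} $\pi^z$ is given by
\[
(\pi^z)^{t+1}_j=|P_z(j)|\quad\text{for } 0\leq t\leq s \text{ and } z_{t+1}<j\leq z_t,
\]
all other entries being zero.
\end{definition}

This table is tame with polynomial $P_z$, and
\begin{equation}\label{chi pure}
\chi_t(\pi^z;j)=\begin{cases}P_z(j)&\text{if } j>z_t,\\ 0&\text{if } j\leq z_t.\end{cases}
\end{equation}

A vector bundle $\cE$ on a linear subspace $\PP^s\subseteq\PP^{n-1}$ is \emph{supernatural} with roots $z_1>\cdots>z_s$ if its Hilbert polynomial is a positive multiple of $P_z$ and $H^i(\cE(j))=0$ unless $i$ is the number of roots greater than $j$. Such bundles exist over every field \cite[Theorems 6.1 and 6.4]{ES09}. For a coherent sheaf $\cF$, the module $M=\Gamma_{>a}(\cF)=\bigoplus_{j>a}H^0(\cF(j))$ is finitely generated, and
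\begin{equation}\label{sections}
H^0_\m(M)=0,\qquad H^1_\m(M)=\bigoplus_{j\leq a}H^0(\cF(j)),\qquad H^{i+1}_\m(M)_j=H^i(\cF(j))\ \ (i\geq1).
\end{equation}
Thus the table of $\Gamma_{>z_0}(\cE)$ is a multiple of $\pi^z$, and $\pi^z\in\cC$.

We write $[d_0,\ldots,d_m]\psi=\sum_l\psi(d_l)/\prod_{k\neq l}(d_l-d_k)$ for the divided difference of a function $\psi$. It vanishes on polynomials of degree less than $m$.

\begin{definition}
Let $0\leq c<n$ and $c\leq m\leq n$, let $d=(d_0>\cdots>d_m)$, and let $t_l$ be as in (\ref{ineq}). For a tame table $h$ we set
\[
L_{c,d}(h)=\sum_{l=0}^m\frac{\chi_{t_l}(h;d_l)}{\prod_{k\neq l}(d_l-d_k)}.
\]
\end{definition}

Put $\beta_l=1/\prod_{k\neq l}|d_l-d_k|$. If $m\geq\dim h$, then $[d_0,\ldots,d_m]P_h=0$, so that
\begin{equation}\label{upper}
L_{c,d}(h)=\sum_{l=0}^m\sum_{i>t_l}(-1)^{i-l}\beta_l\,h^i_{d_l}.
\end{equation}
For $m=n$ this is the left-hand side of (\ref{ineq}). When $c\geq1$, the $L_{c,d}$ are, up to scaling, the functionals of \cite[Section 1]{ES10} for the associated sheaf. Those with $c=0$ depend on the module as well. The spectral sequence method below is that of Eisenbud and Schreyer.

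\begin{proposition}\label{positivity}
Every table in $\cC$ satisfies (\ref{ineq}).
\end{proposition}
\begin{proof}
By \cite[Theorem 0.1]{ES09} and the Herzog--K\"uhl equations, some module $C$ of finite length has a free resolution $F$ with $F_l=S(d_l)^{\nu\beta_l}$ for $0\leq l\leq n$, where $\nu>0$. Tensor $F$ with the \v Cech complex of $M$ and take the part of degree zero. Since $C$ has finite length, we obtain a spectral sequence
\[
E_1^{l,i}=\big(H^i_\m(M)_{d_l}\big)^{\nu\beta_l}\ \Longrightarrow\ \Tor_{l-i}^S(C,M)_0 .
\]
Call $i-l$ the degree of the position $(l,i)$. Each differential raises the degree by one and strictly lowers $l$, and $E_\infty$ vanishes in positive degrees.

The set $\Omega=\{(l,i)\mid i>t_l\}$ consists of all positions of degree at least $2$, those of degree $1$ with $l\geq c$, and those of degree $0$ with $l>c$. So if a differential starts or ends at a position of $\Omega$ of odd degree, its other end lies in $\Omega$ too. It follows that $\sum_\Omega(-1)^{i-l}\dim E_k^{l,i}$ does not increase with $k$. For $k=\infty$ this sum is non-negative, and for $k=1$ it is $\nu$ times the left-hand side of (\ref{ineq}).
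\end{proof}

\begin{lemma}\label{shorten}
Let $h$ be tame and $a\in\ZZ$. If (\ref{ineq}) holds whenever $d_0\leq a$, then $L_{c,d}(h)\geq0$ for all $c\leq m\leq n$ and all $d=(d_0>\cdots>d_m)$ with $d_0\leq a$.
\end{lemma}
\begin{proof}
We use descending induction on $m$. Append $x\ll 0$ to $d$. Then $t_{m+1}=m$, and $\chi_m(h;x)=O(|x|^{m-1})$ by (\ref{chi}). Hence $|x|\,L_{c,(d,x)}(h)\to L_{c,d}(h)$ as $x\to-\infty$.
\end{proof}

We end the section with two facts on series. Series of tables converge entrywise, and series of polynomials converge coefficientwise.

\begin{lemma}\label{growth}
Let $h=\sum_{z\in Z}\alpha_z\pi^z$, where $\alpha_z>0$, all $z\in Z$ have the same first term $z_0=a$, and $\sum\alpha_zP_z(a+1)<\infty$. Then $h$ is tame and $P_h=\sum\alpha_zP_z$. If no element of $Z$ has length $t$, then $h^{t+1}_j=o(|j|^t)$ as $j\to-\infty$.
\end{lemma}
\begin{proof}
The coefficients of $P_z$ in powers of $x-a-1$ lie between $0$ and $2^nP_z(a+1)$. So $\sum\alpha_zP_z$ converges, and it equals $\sigma_0(h;j)$ for $j\leq a$. If $z_{t+1}<j\leq z_t$, then $|P_z(j)|\leq(a-j)^tP_z(a+1)$. Hence, for $j\leq a$,
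\[
h^{t+1}_j\leq (a-j)^t\sum_{z:\ z_{t+1}<j\leq z_t}\alpha_zP_z(a+1).
\]
The sum is bounded. A given $z$ of length different from $t$ does not contribute to it for $j\ll0$, so the last claim follows by dominated convergence.
\end{proof}

\begin{lemma}\label{rigid}
Let $h=\sum_{y\in Y}\alpha_y\pi^y$ be tame, with $\alpha_y>0$ and $P_h=\sum\alpha_yP_y$. Let $(z_0,\ldots,z_p)$ be a root sequence such that $\chi_0(h;z_0)=0$ and $y_0\leq z_0$ for all $y\in Y$. If $p\geq 1$, assume also that the columns $z_1,\ldots,z_p$ of $h$ vanish and that $y_{p+1}<z_p$ for all $y\in Y$. Then every $y\in Y$ begins with $z_0,\ldots,z_p$.
\end{lemma}
\begin{proof}
By (\ref{chi pure}), $\chi_0(\pi^y;z_0)$ is non-negative, and it is positive if $y_0<z_0$. So $y_0=z_0$. A column $j\leq y_0$ of $\pi^y$ vanishes only if $P_y(j)=0$. Thus $z_1,\ldots,z_p$ are roots of $P_y$, and they are the first $p$ roots because $y_{p+1}<z_p$.
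\end{proof}

\section{Decomposition into series of pure tables}\label{sec series}

A table $h$ is \emph{bounded by} a root sequence $z$ if $h^1_j=0$ for $j>z_0$, and $h^{t+1}_j=0$ for $t\geq1$ and $j\geq z_t$. A non-zero tame table is bounded by a least root sequence $z(h)$. It has length $s=\dim h-1$, and is found by choosing $z_s,\ldots,z_0$ in turn as small as possible. Note that $z(\pi^z)=z$.

The \emph{corners} of $z$ are the positions of the rightmost non-zero entries in the non-zero rows of $\pi^z$. There is a corner in row $t+1$ exactly when lowering $z_t$ by one gives a root sequence. Hence a table $h$ bounded by $z$ has $z(h)=z$ if and only if it is non-zero at every corner of $z$.

\begin{definition}
Let $0\leq p<s<n$. A \emph{block of type $(p,s)$} is a table $b=\sum_{k\geq 1}\alpha_k\pi^{z^{(k)}}$ as in Lemma \ref{growth}, where $z^{(1)}>z^{(2)}>\cdots$ all have length $s$ and the same initial terms $z_0,\ldots,z_p$, and $z^{(k)}_{p+1}\to-\infty$.
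\end{definition}

The next proof follows the algorithm of \cite{ES10}. We need it for tables that are not known to come from a module.

\begin{proposition}\label{series}
Let $h\neq0$ be a tame table with non-negative entries which satisfies (\ref{ineq}) whenever $d_0\leq z_0(h)$. Then $h=\sum_{z\in Z}\alpha_z\pi^z$ for a unique chain $Z$ and unique real numbers $\alpha_z>0$. We have $P_h=\sum\alpha_zP_z$, and the series consists of finitely many single terms and finitely many blocks.
\end{proposition}
\begin{proof}
Call $g=h-\sum_{y\in Y}\alpha_y\pi^y$, with all $\alpha_y>0$, a \emph{remainder} if $g$ is tame and non-negative, $P_g=P_h-\sum\alpha_yP_y$, and $g$ is bounded by every $y\in Y$. Let $g$ be a non-zero remainder, and let $z=z(g)$ have length $s$. By (\ref{chi pure}) and Lemma \ref{shorten},
\begin{equation}\label{below}
L_{c,d}(g)=L_{c,d}(h)\geq0\qquad\text{whenever } d_l\leq z_{t_l}\text{ for all } l.
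\end{equation}

\emph{Step 1: subtracting a pure table.} Let $\alpha>0$ be the least ratio of the entries of $g$ and $\pi^z$ at a corner of $z$. We claim that $g-\alpha\pi^z\geq0$. Let $(t+1,j^*)$ be a corner and $z_{t+1}<j<j^*$. Take $c=t$ and
\[
d=(z_1,\ldots,z_t,\,j^*,\,j,\,z_{t+1},\ldots,z_s).
\]
Then (\ref{below}) applies. Since $g$ is bounded by $z$, formula (\ref{upper}) reduces to $L_{c,d}(g)=\beta_{t+1}g^{t+1}_j-\beta_tg^{t+1}_{j^*}$. The same formula holds for $\pi^z$, where the value is zero by (\ref{chi pure}). So the ratio of $g$ to $\pi^z$ at $(t+1,j)$ is at least the ratio at $(t+1,j^*)$, which proves the claim. Thus $g-\alpha\pi^z$ is a remainder, bounded by a root sequence smaller than $z$.

\emph{Step 2: a lower bound for $z_0$.} Let $d_l=z_{l+1}$ for $l<s$, and let $(s+1,d_s)$ be the corner in row $s+1$. Then $P_g(d_l)=\chi_{l+1}(g;d_l)$ for all $l$. By (\ref{below}), for $0\leq k\leq s$,
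\[
[d_0,\ldots,d_k]P_g=L_{k,(d_0,\ldots,d_k)}(g)+\frac{g^{k+1}_{d_k}}{\prod_{l<k}(d_l-d_k)}\geq0,
\]
and the inequality is strict for $k=s$. Newton's interpolation formula now gives $P_g(j)>0$ for $j>z_0$. Choose $j_0$ such that $\chi_0(h;j)=0$ for $j\leq j_0$. If $z_0<j_0$, then $0<P_g(j_0)=\chi_0(g;j_0)\leq\chi_0(h;j_0)=0$, which is absurd. So $z_0\geq j_0$.

\emph{Step 3: passing to the limit.} Start from $h$ and repeat Step 1. If we never reach zero, we get remainders $g_k$ with strictly decreasing sequences $z^{(k)}=z(g_k)$. By Step 2, after finitely many steps these have constant length $s$ and constant terms $z_0,\ldots,z_p$, while $z^{(k)}_{p+1}\to-\infty$, for some $0\leq p<s$. The numbers $P_{g_k}(z_0+1)$ are positive by Step 2, so the tables subtracted from then on add up to a block. By Lemma \ref{growth}, $g_\infty=\lim g_k$ is again a remainder. Its rows of index greater than $p+1$ vanish, so the dimension has dropped. We continue with $g_\infty$, and reach zero after at most $n$ such limits.

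\emph{Uniqueness.} Let $h=\sum_{z\in Z}\alpha_z\pi^z$ be any expression along a chain. All elements of $Z$ are at most $z(h)$, so every non-empty subset of $Z$ has a largest element. The largest element $z$ of $Z$ bounds $h$, so $z=z(h)$. The table $h-\alpha_z\pi^z$ is non-negative, and it is zero or bounded by the next element of $Z$. Hence it vanishes at a corner of $z$, and $\alpha_z$ is the number chosen in Step 1. Repeating this, we see that the algorithm recovers the given expression.
\end{proof}

\begin{lemma}\label{rational}
In Proposition \ref{series}, assume that $h\in\TT$. Then all $\alpha_z$ are rational and all the blocks lie in $\TT$. In a block of type $(p,s)$ of the series, row $p+1$ agrees for $j\ll0$ with a non-zero polynomial of degree less than $p$. In particular $p\geq1$.
\end{lemma}
\begin{proof}
If a remainder lies in $\TT$, then Step 1 produces a rational coefficient and another remainder in $\TT$. So it is enough to consider a block $b=g-g_\infty$ of type $(p,s)$ with $g\in\TT$. Its rows of index greater than $p+1$ are those of $g$, and its rows $1,\ldots,p$ vanish for $j\ll0$. Hence there is $U\in\QQ[x]$ such that $(-1)^pb^{p+1}_j=P_b(j)-U(j)$ for $j\ll0$.

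The entries $b^{p+1}_j$ are positive for $j<z_p$, and they are $o(|j|^p)$ by Lemma \ref{growth}. So $P_b-U$ is non-zero, of degree less than $p$. Since $Q=\prod_{t=1}^p(x-z_t)$ divides $P_b$, the polynomial $U-P_b$ is the remainder of $U$ on division by $Q$. Therefore $P_b\in\QQ[x]$. For $t\leq p$, the number $\sigma_t(b;j)$ is $P_b(j)$ if $j\leq z_t$ and $0$ otherwise. For $t>p$ it is $\sigma_t(g;j)$. It follows that $b$ and $g_\infty$ lie in $\TT$.
\end{proof}

\section{Hecke algebras and supernatural bundles}\label{sec Hecke}

In this section $K=\kk(q)$, with $q$ an indeterminate, $S=K[x_1,\ldots,x_n]$, $V=S_1$ and $s=n-1$. Our goal is Proposition \ref{diagonal}. In characteristic zero, the pure resolutions below are analogues of those of Eisenbud, Fl\o ystad and Weyman \cite{EFW}, whose exactness was deduced from compositions of Pieri maps by Sam and Weyman \cite{SW}. The bundles are analogues of those of Erman and Sam \cite{ErS}.

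Define an operator on $V\otimes V$ by
\[
T(x_a\otimes x_b)=\begin{cases}q\,x_b\otimes x_a&\text{if } a\leq b,\\ x_b\otimes x_a+(q-1)\,x_a\otimes x_b&\text{if } a>b,\end{cases}
\]
and let $T_i$ act as $T$ on the factors $i$ and $i+1$ of $V^{\otimes d}$. After each monomial tensor is rescaled by $q$ to the number of its inversions, this is the usual action of the Hecke algebra $\mathcal H_d$ on a direct sum of permutation modules. The reason for this normalization (compare \cite{DD}) is that
\[
\operatorname{im}(T-q)=\ker(T+1)=\operatorname{span}\{x_a\otimes x_b-x_b\otimes x_a\}.
\]
Hence $V^{\otimes d}/\sum\operatorname{im}(T_i-q)$ is the \emph{ordinary} symmetric power $S_d$, and $\bigcap\ker(T_i+1)$ is the ordinary exterior power $\Lambda^dV$.

Let $\mathcal U_d$ be the commutant of $\mathcal H_d$ on $V^{\otimes d}$, that is, the $q$-Schur algebra. The inclusions $\mathcal U_{d+e}\subseteq\mathcal U_d\otimes\mathcal U_e$ define tensor products of modules. We call maps of such modules \emph{equivariant}. The multiplication of $S$ and the comultiplication of $\Lambda V$ are equivariant. Since $q$ is not a root of unity, the following standard facts hold in every characteristic (see \cite{Hoefsmit} and \cite[Chapters 3 and 4]{Mathas}).

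\begin{enumerate}[(H1)]
\item The algebra $\mathcal U_d$ is split semisimple. Its simple modules are indexed by the partitions of $d$ with at most $n$ parts, and their dimensions are given by Weyl's formula. For $u=(u_1>\cdots>u_n\geq-n)$ we write $W(u)$ for the module of the partition $(u_i+i)_i$, so that $\dim W(u)=\prod_{i<j}(u_i-u_j)/(j-i)$.
\item (Pieri's rule.) Both $S\otimes W(u)$ and $W(u)\otimes S$ are the sum of one copy of each $W(v)$ for which $v/u$ is a \emph{horizontal strip}, that is, $u_i\leq v_i<u_{i-1}$ for all $i$, with no upper bound on $v_1$. Likewise, $W(u)\otimes\Lambda V$ is the sum of one copy of each $W(v)$ for which $v/u$ is a \emph{vertical strip}, that is, $v-u\in\{0,1\}^n$.
\item (Seminormal form.) The space of equivariant maps $W(v)\to W(u)\otimes V^{\otimes a}$ has a basis indexed by the saturated chains $u=u^0<\cdots<u^a=v$, obtained by composing the inclusions $W(u^k)\subseteq W(u^{k-1})\otimes V$. In this basis the operator $T_i$ of $V^{\otimes a}$ is block diagonal. Two chains that differ only in $u^i$ form a $2\times2$ block whose off-diagonal entries are both non-zero, and the other blocks have size one.
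\end{enumerate}
The mirror image of (H3) holds for $V^{\otimes a}\otimes W(u)$, because $T_i\mapsto T_{d-i}$ is an inner automorphism of $\mathcal H_d$.

\begin{lemma}\label{Pieri}
Let $u\leq u'\leq v$, and put $b=\sum_i(u_i'-u_i)$.
\begin{enumerate}
\item If $v/u$ is a horizontal strip, then the $S$-linear map $S\otimes W(u')\to S\otimes W(u)$ extending the inclusion $W(u')\subseteq S_b\otimes W(u)$ is non-zero on $W(v)$.
\item If $v/u$ is a vertical strip, then the map $W(u)\otimes\Lambda V\to W(u')\otimes\Lambda V$, given by comultiplication and the projection $W(u)\otimes\Lambda^bV\to W(u')$, is non-zero on $W(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any two saturated chains from $u$ to $v$ are connected by changes of one term at a time. By (H3), a common eigenvector of all the $T_i$, in the space considered there or in its dual, therefore has all its coordinates non-zero.

(1) Composing with $V^{\otimes a}\to S_a$ maps the space of equivariant maps $W(v)\to V^{\otimes a}\otimes W(u)$ onto a line. This functional is a common eigenvector, with eigenvalue $q$. So it is non-zero on the basis vector of a chain through $u'$. The resulting non-zero map $W(v)\to S_a\otimes W(u)$ factors through the map in the statement.

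(2) The inclusion $W(v)\subseteq W(u)\otimes\Lambda^aV\subseteq W(u)\otimes V^{\otimes a}$ is a common eigenvector, with eigenvalue $-1$. Projecting $W(u)\otimes V^{\otimes b}$ onto its $W(u')$-isotypic part retains its coordinates at the chains through $u'$. So the result is non-zero.
\end{proof}

\begin{lemma}\label{EFW}
Let $u_0>\cdots>u_n\geq-n$, and let $u^{[l]}$ be this sequence with $u_l$ omitted. The modules $F_l=S(u_l)\otimes W(u^{[l]})$, with the maps of Lemma \ref{Pieri} (1), form a graded free resolution of a module of finite length.
\end{lemma}
\begin{proof}
Put $u_{-1}=\infty$. For $0\leq l\leq n$ let $X_l$ be the set of $v$ such that $u_{i-1}\leq v_i<u_{i-2}$ for $i\leq l$, and $u_i\leq v_i<u_{i-1}$ for $i>l$. Put $X_{n+1}=\emptyset$. These sets are disjoint, and by (H2) the summands of $F_l$ are indexed by $X_l\cup X_{l+1}$. By Lemma \ref{Pieri} (1), the map $F_l\to F_{l-1}$ is non-zero exactly on the summands indexed by $X_l$. So $F$ is acyclic, and the summands of its cokernel are indexed by the finite set $X_0$.
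\end{proof}

\begin{lemma}\label{Bott}
Let $y=(y_1>\cdots>y_s\geq1)$ and $m_0>y_1$. Let $M=\bigoplus_{m\geq m_0}W(m,y)$ be a torsion-free $S$-module, graded by $m$, whose multiplication maps $M_m\otimes V\to M_{m+1}$ are equivariant. Then $\widetilde M$ is a supernatural bundle on $\PP^s$ with roots $y$, and $H^0(\widetilde M(m))=M_m$ for $m\geq m_0$.
\end{lemma}
\begin{proof}
The multiplication maps are non-zero, hence surjective, so $M$ is finitely generated. We use the Tate resolution \cite[Theorem 4.1]{EFS}. For $m\gg0$ the Koszul differentials give an exact complex $M_m\otimes\Lambda V\to M_{m+1}\otimes\Lambda V\to\cdots$ of free $\Lambda V^*$-modules. If it is continued to the left by a minimal free resolution, then its term in cohomological degree $e$ is $\bigoplus_{i+j=e}H^i(\widetilde M(j))\otimes\Lambda V$, with $H^i(\widetilde M(j))$ in internal degree $j$.

For an integer $j\geq-n$ not occurring in $y$, let $u(j)$ be the decreasing rearrangement of $(j,y)$, and let $B^j=W(u(j))\otimes\Lambda V$, with $W(u(j))$ in internal degree $j$. Let $j_-<j<j_+$ be the nearest integers not occurring in $y$. Then $u(j_+)$ is obtained from $u(j)$ by raising the entries $j,\ldots,j_+-1$ by one. So Lemma \ref{Pieri} (2) gives a minimal $\Lambda V^*$-linear map $B^j\to B^{j_+}$. For $j\geq m_0$ it is the Koszul differential, up to a scalar.

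Let $j>-n$ and let $W(v)$ be a summand of $B^j$. If the entry $j$ of $u(j)$ is raised in $v$, then so are the entries $j+1,\ldots,j_+-1$. In this case $W(v)$ occurs in $B^{j_+}$ and not in $B^{j_-}$. If it is not raised, then neither are $j-1,\ldots,j_-+1$. In this case $W(v)$ occurs in $B^{j_-}$ and not in $B^{j_+}$. By Lemma \ref{Pieri} (2), the sequence $B^{j_-}\to B^j\to B^{j_+}$ is exact.

The term $B^j$ sits in cohomological degree $j+\#\{t\mid y_t>j\}$. Thus we have found the Tate resolution in all cohomological degrees $e\geq0$, and we read off that $H^*(\widetilde M(y_t))=0$ for $1\leq t\leq s$. By \cite[Theorem 0.1]{ES10}, the cohomology table of $\widetilde M$ is a positive series of supernatural tables. Only the one with roots $y$ vanishes in these $s$ columns. So $\widetilde M$ has supernatural cohomology, and it is locally free because its intermediate cohomology has finite length. Finally, $M_m\to H^0(\widetilde M(m))$ is injective, and by (H1) both dimensions are given by the Hilbert polynomial.
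\end{proof}

\begin{proposition}\label{diagonal}
Let $1\leq r\leq s$, and let $w_0>\cdots>w_s$ be integers such that $w_0,\ldots,w_r$ are consecutive. There are an integer $\kappa>0$, vector bundles $\cE_0,\ldots,\cE_r$ on $\PP^s_K$, and maps $\delta_l\colon\cE_l\to V\otimes\cE_{l-1}$ with the following properties.
\begin{enumerate}
\item The bundle $\cE_l$ is supernatural with roots $\{w_k\mid k\neq l\}$, and $\dim H^l(\cE_l(w_l))=\kappa$.
\item For each $m>w_0$, some module of finite length has a pure resolution $F$ with twists $m,w_0,\ldots,w_s$, such that $F_0=S(m)^\kappa$ and $F_{l+1}=S(w_l)\otimes H^0(\cE_l(m))$ for $0\leq l\leq r$, and such that $F_{l+1}\to F_l$ is induced by $\delta_l$ for $1\leq l\leq r$.
\end{enumerate}
\end{proposition}
\begin{proof}
After a twist we may assume that $w_s\geq1$. Let $w^{[l]}$ be $w$ with $w_l$ omitted. We construct modules $M^{(l)}=\bigoplus_{m>w_0}W(m,w^{[l]})$ as in Lemma \ref{Bott}, with $S$ acting on the right.

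Let $u=(w_1+1,\ldots,w_s+1,w_s)$. Among the summands $W(v)$ of the free module $W(u)\otimes S$, those with $v=(m,w^{[0]})$ are the ones for which $v_2,\ldots,v_n$ are as large as possible. So their sum over $m>w_0$ is a submodule $M^{(0)}$.

For $1\leq l\leq r$, the sequence $w^{[l]}$ is obtained from $w^{[l-1]}$ by raising one entry by one. So $W(m,w^{[l]})$ occurs once in $V\otimes M^{(l-1)}_m$. Let $M^{(l)}\subseteq V\otimes M^{(l-1)}$ be the sum of these summands. It is a submodule, since $W(m+1,w^{[l]})$ is the only summand common to $W(m,w^{[l]})\otimes V$ and $V\otimes W(m+1,w^{[l-1]})$. By induction it is torsion-free.

Let $\cE_l$ be the sheaf of $M^{(l)}$, let $\delta_l$ be the inclusion, and let $\kappa=\dim W(w)$. Part (1) follows from Lemma \ref{Bott} and Weyl's formula. In degree $m$, the map $\delta_l$ is the inclusion used in Lemma \ref{Pieri} (1). So (2) is Lemma \ref{EFW} for the sequence $(m,w_0,\ldots,w_s)$.
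\end{proof}

\section{Tail tables}\label{sec tails}

\begin{definition}\label{def tail}
Let $p,r\geq1$ with $s=p+r<n$. Let $z=(z_0,\ldots,z_p)$ be a root sequence, and let $f\in\QQ[x]$ have degree less than $p$ and be positive for $x\ll0$. For $N>-z_p$, let $P$ be the polynomial of degree at most $s$ such that
\[
P(z_1)=\cdots=P(z_p)=0,\qquad P(j)=(-1)^pf(j)\ \text{ for } -N-r\leq j\leq-N.
\]
The \emph{tail table} $\tau=\tau_N(z,f,r)\in\TT$ has the entries
\begin{align*}
\tau^{t+1}_j&=(-1)^tP(j)&&\text{for } 0\leq t<p\text{ and } z_{t+1}<j\leq z_t,\\
\tau^{p+1}_j&=(-1)^pP(j)&&\text{for } -N<j\leq z_p,\\
\tau^{p+1}_j&=f(j),\qquad \tau^{s+1}_j=(-1)^s\big(P(j)-(-1)^pf(j)\big)&&\text{for } j\leq-N,
\end{align*}
and is zero elsewhere.
\end{definition}

\begin{example}
The generators in \cite{CDS} fit into this picture. For $i\geq 1$, the table of $\kk[x_1,\ldots,x_i]$ is a multiple of a pure table with consecutive roots. For $n\geq3$, the table of $(x_1,x_2)^mS$ is a tail table with $r=1$, $p=N=n-2$ and $z=(m-1,m-1,m-2,\ldots,m-p)$.
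\end{example}

\subsection{Realizing tail tables}
The polynomial $f$ will come from the Hilbert polynomial of an auxiliary module whose first syzygies lie in low degrees.

\begin{lemma}\label{low}
Let $S$ be a polynomial ring in $n=p+r+1$ variables over a field, and let $B\in\ZZ$. Let $\varphi\in\QQ[x]$ have degree less than $p$ and positive leading coefficient. Some positive multiple of $\varphi$ is the Hilbert polynomial of a finitely generated graded module $A$ such that the terms $0,\ldots,r$ of its minimal free resolution are generated in degrees at most $B$.
\end{lemma}
\begin{proof}
We use induction on $e=\deg\varphi$. Let $c=n-e-1\geq r+1$. The ideal $(x_1,\ldots,x_c)^k$ has a linear resolution. So a suitable shift $A^{(k)}$ of the canonical module of $S/(x_1,\ldots,x_c)^k$ has the terms $0,\ldots,c-1$ of its resolution generated in degrees $B-c+1,\ldots,B$. Its Hilbert polynomial has degree $e$, which settles the case $e=0$.

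Over the polynomial ring in $x_{c+1},\ldots,x_n$, the module $A^{(k)}$ is free, with $\binom{i+c-1}{c-1}$ generators of degree $B-c+k-i$ for $0\leq i<k$. Their average degree is $\mu=B-c+1+\frac{k-1}{c+1}$. For $e\geq1$ the Hilbert polynomial is therefore a positive multiple of
\[
x^e+e\Big(\frac{e+1}2-\mu\Big)x^{e-1}+\cdots.
\]
Subtract from $\varphi$ the multiple of this polynomial with the same leading term. For $k\gg0$ the difference has degree $e-1$ and positive leading coefficient. We conclude by induction, taking direct sums.
\end{proof}

\begin{proposition}\label{realize}
Given $z$, $f$ and $r$, the table $\tau_N(z,f,r)$ belongs to $\cC$ for all $N\gg0$.
\end{proposition}
\begin{proof}
Passing to a quotient of $S$, we may assume that $n=s+1$. We may also work over $K=\kk(q)$. Indeed, by generic freeness, a finitely generated graded $K[x_1,\ldots,x_n]$-module has a model over $R[x_1,\ldots,x_n]$, for some principal localization $R$ of $\kk[q]$, such that the model and its $\Ext$ modules into the ring are $R$-free. By local duality, its fibre over a closed point of $\operatorname{Spec}R$ has the same table. This fibre is defined over a finite extension of $\kk$, and restricting scalars multiplies the table by the degree.

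Apply Proposition \ref{diagonal} to
\[
w=(N+r,\ldots,N+1,N,\,-z_p,\ldots,-z_1).
\]
Let $A$ be given by Lemma \ref{low} for $B=w_s=-z_1$ and $\varphi(x)=f(-x)$. It does not depend on $N$, so we may assume that its Hilbert function is polynomial in degrees at least $N$. Thus $\kappa\dim A_m=\nu f(-m)$ for $m\geq N$, with $\nu\in\QQ_{>0}$. The maps $\delta_l$ and the multiplication of $A$ give a complex of vector bundles
\[
\cD\colon\quad \cE_r\otimes A_{w_r}\longrightarrow\cE_{r-1}\otimes A_{w_{r-1}}\longrightarrow\cdots\longrightarrow\cE_0\otimes A_{w_0},
\]
which we place in cohomological degrees $0,\ldots,r$.

Let $m>w_0$, and let $C$ be the module resolved by the complex $F$ of Proposition \ref{diagonal} (2). Its socle lies in degree $-w_s-n$, so $C$ vanishes in degrees at least $-B$. Computing with the resolution of $A$, we find $\Tor_i(C,A)_0=0$ for $i\leq r$. Computing with $F$, this says that
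\begin{equation}\label{strand}
H^0(\cD^0(m))\longrightarrow\cdots\longrightarrow H^0(\cD^r(m))\longrightarrow A_m^{\oplus\kappa}\longrightarrow0
\end{equation}
is exact. Taking $m\gg0$, we see that $\cD$ is exact in degrees $1,\ldots,r-1$, and that its last cohomology sheaf has dimension less than $p$.

It follows that the dual complex $\mathcal Hom(\cD,\omega_{\PP^s})$, which has length $r$, is acyclic outside a closed set of codimension at least $r+1$. By the acyclicity lemma \cite{PS}, a complex of finite free modules of length $r$ over a local ring of depth at least $r$ is acyclic if its higher homology has finite length. Applying this at the generic points of the support of the higher homology, we see that the dual complex resolves a coherent sheaf $\cG$. By Serre duality, $H^t(\cG(j))$ is dual to $\HH^{s-t}(\cD(-j))$. We obtain the following.
\begin{enumerate}[(i)]
\item If $j<-N-r$, then the terms of $\cD(-j)$ have only $H^0$. By (\ref{strand}), $H^t(\cG(j))=0$ for $t\neq p,s$, and $\dim H^p(\cG(j))=\nu f(j)$.
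\item If $-N-r\leq j\leq-N$, then $-j=w_l$ for some $l\leq r$. The only contribution is $H^l(\cE_l(w_l))\otimes A_{w_l}$, in total degree $r$. So $H^t(\cG(j))=0$ for $t\neq p$, and $\dim H^p(\cG(j))=\nu f(j)$.
\item If $j\in\{z_1,\ldots,z_p\}$, then $-j$ is a root of every $\cE_l$, so $H^*(\cG(j))=0$.
\item If $j>-N$ is any other integer, and exactly $k$ of $z_1,\ldots,z_p$ exceed $j$, then every $\cE_l(-j)$ has cohomology only in degree $s-k$. So $H^t(\cG(j))=0$ for $t>k$.
\end{enumerate}

Let $h$ be the table of $\Gamma_{>z_0}(\cG)$. By (\ref{sections}) and (ii)--(iv), it is bounded by the root sequence $(z_0,\ldots,z_p,-N,\ldots,-N-r+1)$. Expand $h$ by Propositions \ref{positivity} and \ref{series}. By (iii) and Lemma \ref{rigid}, every root sequence that occurs begins with $z_0,\ldots,z_p$. Hence $P_h$ vanishes at $z_1,\ldots,z_p$. Moreover, for $t\leq p$, the number $\sigma_t(h;j)$ equals $P_h(j)$ if $j\leq z_t$ and $0$ otherwise. Now (ii) gives $P_h=\nu P$. This determines rows $1,\ldots,p$. It also determines row $p+1$ for $j\geq-N-r$, where all higher rows vanish. The remaining entries are determined by (i) and $\sigma_p$. We conclude that $h=\nu\,\tau_N(z,f,r)$.
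\end{proof}

\subsection{Subtracting tail tables}
Fix $r\geq 1$. Let $I$ be $\ZZ$ or a set of the form $\ZZ\cap(-\infty,x_0]$. Call a function on $I$ \emph{monotone} if all its divided differences of orders $0,\ldots,r+1$ are non-negative. We use the following elementary facts.

\begin{enumerate}[(M1)]
\item A divided difference is a convex combination of divided differences of the same order at consecutive integers. So $\psi$ is monotone if its consecutive differences of order $r+1$ are non-negative, and those of lower order are non-negative for $x\ll0$.
\item Products of monotone functions are monotone, by the Leibniz rule. For $d\leq d'$, the functions $1/(d-x)$ and $(d'-x)/(d-x)$ are monotone on $x<d$.
\item A rational function that is non-negative for $x\ll0$ and tends to $0$ at $-\infty$ is monotone on some half-line, since its first $r+1$ derivatives are non-negative there.
\item If $\psi$ is monotone and $d_0>\cdots>d_k$ with $k\leq r+1$, then $[d_0,\ldots,d_k]\psi\leq\psi(d_0)/\prod_{l=1}^k(d_0-d_l)$. This follows from the recursion for divided differences.
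\end{enumerate}

\begin{proposition}\label{subtract}
Let $b\in\TT$ be a block of type $(p,s)$ with $p\geq 1$, whose root sequences begin with $z=(z_0,\ldots,z_p)$. Let $r=s-p$, and let $f$ be the polynomial such that $b^{p+1}_j=f(j)$ for $j\ll0$. For all $N\gg0$, the table $b-\tau_N(z,f,r)$ is a series of pure tables with non-negative coefficients.
\end{proposition}
\begin{proof}
As in Lemma \ref{rational}, $f$ is positive for $x\ll0$ and has degree less than $p$, so the tail table is defined.

\emph{Step 1: dividing by the fixed roots.} Put $Q=\prod_{t=1}^p(x-z_t)$ and $a=z_p-1$. Write $b=\sum_y\alpha_y\pi^{(z,y)}$, where $y=(y_1>\cdots>y_r)$, and set $\ov b=\sum_y\alpha_y\pi^{(a,y)}$. We regard $\ov b$ as a tame table with $r+1$ rows. Its entries are $\ov b^{\,i}_j=b^{p+i}_j/|Q(j)|$ for $j\leq a$, and zero for $j>a$.

For $1\leq i\leq r$ and $x\leq a$, let $\psi_i(x)=\ov b^{\,i}_x/(a+1-x)^{i-1}$. For $x\ll0$ this is a non-negative rational function, and it tends to $0$ by Lemma \ref{growth}. By (M3) we can choose $x_0\leq a$ such that all $\psi_i$ are monotone on $x\leq x_0$, and such that $g=\psi_1$ equals $f/|Q|$ there.

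For $-N\leq x_0$, let $R_N$ be the polynomial of degree at most $r$ that agrees with $g$ at $-N-r,\ldots,-N$. The divided differences of $g$ of order $k$ at these points are $O(N^{-k-1})$. By Newton's formula, the coefficients of $R_N$ are $O(1/N)$. Let $g_N$ be equal to $g$ on $x\leq-N$, and to $R_N$ on $x\geq-N-r$. Each consecutive difference of $g_N$ of order $r+1$ is either zero or a difference of $g$ within $x\leq-N$. By (M1),
\begin{equation}\label{mono}
g_N\text{ is monotone on }\ZZ,\qquad g-g_N\text{ is monotone on } x\leq x_0.
\end{equation}
Let $\ov\tau_N$ be the table whose only non-zero entries lie in columns $j\leq a$, and are $g_N(j)$ in row $1$ and $(-1)^r(R_N(j)-g_N(j))$ in row $r+1$. It is tame, with polynomial $R_N$. For $N\gg0$ we will apply Proposition \ref{series}, with $r+1$ in place of $n$, to $h_N=\ov b-\ov\tau_N$. Note that $\chi_0$ vanishes in the columns $j\leq a$ for all three tables, and that $h_N$ is bounded by $z(\ov b)$ for $N\gg0$.

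\emph{Step 2: $h_N$ is non-negative for $N\gg0$.} In row $1$ this follows from (\ref{mono}) if $j\leq x_0$. For the finitely many $x_0<j\leq a$, we have $g(j)>0$ and $g_N(j)\to0$. In row $r+1$, the entries of $\ov\tau_N$ vanish for $j\geq-N$, and are $O(|j|^r/N)$ uniformly for $j<-N$. A single term of $\ov b$ contributes at least $\varepsilon|j|^r$ to this row for $j\ll0$, with $\varepsilon>0$ independent of $N$. The other rows of $\ov\tau_N$ are zero.

\emph{Step 3: inequalities far to the left.} Let $0\leq c\leq r$ and $a\geq d_0>\cdots>d_{r+1}$. For $1\leq i\leq r$, we have $t_l\geq i$ exactly when $l\geq l_i$, where $l_i=i-1$ if $i\leq c$, and $l_i=i+1$ if $i>c$. Also $t_l\leq r$ for all $l$. So by (\ref{chi}), if $h$ is any of our three tables,
\begin{equation}\label{rows}
L_{c,d}(h)=\sum_{i=1}^r\ [d_{l_i},\ldots,d_{r+1}]\ \frac{h^i_x}{\prod_{k<l_i}(d_k-x)}.
\end{equation}
Let $e=l_1$. Thus $e=0$ if $c\geq1$, and $e=2$ if $c=0$. Suppose that $d_e\leq x_0$, and take $h=h_N$. Since $l_i\geq i-1$, the $i$-th function in (\ref{rows}) is the product of $g-g_N$ (if $i=1$) or $\psi_i$ (if $i>1$) with factors of the forms $(a+1-x)/(d_k-x)$ and $1/(d_k-x)$. By (M2) it is monotone on $x\leq d_{l_i}$. So $L_{c,d}(h_N)\geq0$.

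\emph{Step 4: the remaining inequalities.} Suppose that for infinitely many $N$ there are $c$ and $d$ as above, depending on $N$, with $L_{c,d}(\ov b)<L_{c,d}(\ov\tau_N)$. By Step 3 we have $x_0<d_e\leq d_0\leq a$. Passing to a subsequence, we may assume that $c$ and $d_0,\ldots,d_m$ are constant for some $e\leq m\leq r+1$, and that $d_l\to-\infty$ for $l>m$. By Proposition \ref{positivity}, $L_{c,d}$ is non-negative on every term of $\ov b$.

If $e=0$ and $m=r+1$, then $L_{c,d}(\ov\tau_N)=[d_0,\ldots,d_{r+1}]R_N=0$ for $N\gg0$, a contradiction. In the other cases, put $\rho=\prod_{l>m}(d_e-d_l)$. By (\ref{rows}), (\ref{mono}), (M2) and (M4),
\[
\rho\,L_{c,d}(\ov\tau_N)\leq g_N(d_e)=R_N(d_e)\longrightarrow0.
\]
Now fix a term $\pi^{(a,y)}$ of $\ov b$ with $y_1<d_m$. There is one because $b$ is a block. By (\ref{chi pure}), for $N\gg0$ only the indices $e\leq l\leq m$ contribute to $L_{c,d}(\pi^{(a,y)})$, and
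\[
\rho\,L_{c,d}(\pi^{(a,y)})\longrightarrow[d_e,\ldots,d_m]\ \frac{\prod_{t=1}^r(x-y_t)}{\prod_{k<e}(d_k-x)}.
\]
On $x>y_1$ the numerator has positive divided differences of orders $0,\ldots,r$. Since $m-e\leq r$, the limit is positive, by (M2) and the Leibniz rule. As $L_{c,d}(\ov b)\geq\alpha_yL_{c,d}(\pi^{(a,y)})$, we again have a contradiction.

\emph{Step 5: restoring the fixed roots.} For $N\gg0$, Proposition \ref{series} now expands $h_N$ in pure tables, together with its polynomial. By Lemma \ref{rigid}, applied to the root sequence $(a)$, all of them have the form $\pi^{(a,y)}$, where $y$ now has at most $r$ terms. For a tame table $h$ with $r+1$ rows that vanishes in the columns $j>a$, define $\Theta h$ by
\[
(\Theta h)^{p+i}_j=|Q(j)|\,h^i_j\ \ (i\geq1),\qquad(\Theta h)^{t+1}_j=|Q(j)|\,P_h(j)\ \ (0\leq t<p,\ z_{t+1}<j\leq z_t),
\]
with all other entries zero. Then $\Theta\pi^{(a,y)}=\pi^{(z,y)}$ and $\Theta\ov b=b$. Also $\Theta\ov\tau_N=\tau_N(z,f,r)$, because $QR_N$ is the polynomial $P$ of Definition \ref{def tail}. Applying $\Theta$ to the expansion of $h_N$ finishes the proof.
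\end{proof}

\section{The cone of local cohomology tables}\label{sec cone}

We now restore row $0$, which is zero in pure tables and in tail tables. Write $\epsilon_j=[H^\bullet_\m(\kk(-j))]$.

\begin{theorem}\label{main}
Let $\kk$ be any field. For $h\in\TT$ the following are equivalent.
\begin{enumerate}[(a)]
\item $h\in\cC$.
\item $h$ has non-negative entries and satisfies (\ref{ineq}) for all $0\leq c<n$ and $d_0>\cdots>d_n$.
\item $h$ is a convergent series of tables $\epsilon_j$ and $\pi^z$ with non-negative real coefficients.
\item $h$ is a finite non-negative rational combination of tables $\epsilon_j$, pure tables, and tail tables that belong to $\cC$.
\end{enumerate}
In this case $h=\sum_jh^0_j\epsilon_j+\sum_{z\in Z}\alpha_z\pi^z$ for a unique chain $Z$ and unique $\alpha_z>0$, and all the $\alpha_z$ are rational.
\end{theorem}
\begin{proof}
We may assume that row $0$ vanishes. Proposition \ref{positivity} gives (a) $\Rightarrow$ (b). It also gives (c) $\Rightarrow$ (b), since each inequality involves finitely many entries. Proposition \ref{series} and Lemma \ref{rational} give (b) $\Rightarrow$ (c) and the last assertion. The implication (d) $\Rightarrow$ (a) is clear.

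We prove (b) $\Rightarrow$ (d) for tables whose rows $1,\ldots,k$ have finite support, by descending induction on $k\leq n-1$. The case $k=0$ is the claim. By Proposition \ref{series} and Lemma \ref{rational}, $h$ is a finite sum of positive rational multiples of pure tables and of blocks in $\TT$. Let $b$ be one of these blocks, of type $(p,s)$. Its row $p+1$ has infinite support and $b\leq h$, so $k\leq p<s\leq n-1$. In particular there are no blocks if $k=n-1$.

In general, choose $N$ so large that Propositions \ref{realize} and \ref{subtract} both apply to the tail table $\tau$ attached to $b$. Then $\tau\in\cC$, and $b-\tau\in\TT$ satisfies (c), hence (b). The rows $1,\ldots,p+1$ of $b-\tau$ have finite support. By induction $b-\tau$ satisfies (d), and so does $b$.
\end{proof}

\begin{corollary}\label{rays}
The extremal rays of $\cC$ are exactly those spanned by the tables $\epsilon_j$ and $\pi^z$.
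\end{corollary}
\begin{proof}
Let $0\neq h\in\cC$. If we remove one term from its expansion, what is left lies in $\TT$ and satisfies (c), so it belongs to $\cC$. Thus, if $h$ is extremal, it is a multiple of that term.

The tables $\epsilon_j$ are clearly extremal. Suppose that $\pi^z=h'+h''$ with $h',h''\in\cC$, and expand both summands. Every root sequence $y$ that occurs satisfies $y\leq z$. Lemma \ref{rigid}, applied to the whole sequence $z$, shows that $y=z$.
\end{proof}

\begin{remark}
By Lemma \ref{rational}, blocks require $1\leq p<s<n$. So for $n\leq2$ all expansions are finite, in agreement with \cite{DSS}. For $n\geq3$, row $n-1$ of the table of $(x_1,x_2)S$ is eventually a polynomial of degree $n-3$. In a finite positive combination of pure tables, that row is eventually zero or of degree $n-2$. This recovers Meng's theorem \cite{Meng} that the extremal rays do not generate $\cC$, and shows that tail tables cannot be left out of (d).
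\end{remark}

\subsection{Coherent sheaves}
For $y=(y_1>\cdots>y_s)$ with $0\leq s<n$, let $\gamma^y$ be the cohomology table of a supernatural bundle on $\PP^s\subseteq\PP^{n-1}$ with roots $y$, scaled so that its Hilbert polynomial is monic. By \cite[Theorem 0.2]{ES10}, the table $\gamma(\cF)=(\dim H^i(\cF(j)))_{i,j}$ of a coherent sheaf is uniquely a series $\sum_{y\in Y}\alpha_y\gamma^y$ along a chain $Y$, with positive real coefficients.

\begin{theorem}\label{sheaves}
\leavevmode
\begin{enumerate}
\item A convergent series $\gamma=\sum\alpha_y\gamma^y$ with $\alpha_y>0$ is a rational multiple of the cohomology table of a coherent sheaf on $\PP^{n-1}_\kk$ if and only if its entries are rational, its rows of positive index vanish for $j\gg0$, and each of its rows agrees with a polynomial for $j\ll0$.
\item In the chain decomposition $\gamma(\cF)=\sum_{y\in Y}\alpha_y\gamma^y$ of a coherent sheaf, all the $\alpha_y$ are rational.
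\item The chain $Y$ contains a sequence with exactly $t$ terms if and only if $\cF$ has an associated subvariety of dimension $t$. In particular, $\cF$ is torsion-free if and only if all the $\gamma^y$ come from vector bundles on $\PP^{n-1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The conditions are necessary by Serre vanishing and duality. Conversely, if they hold, the roots of all the $y$ are bounded above by some $a$. Let $h=\sum\alpha_y\pi^{(a,y)}$. Its row $t+1$ is row $t$ of $\gamma$, restricted to $j\leq a$. The sum $\sum\alpha_yP_{(a,y)}(a+1)$ is an entry of $\gamma$, so $h$ is tame by Lemma \ref{growth}. Hence $h\in\TT$. By Theorem \ref{main}, a positive multiple $\nu h$ is the table of a module $M$. The rows of positive index of $\gamma(\widetilde M)$ and $\nu\gamma$ agree. So do the rows of index $0$, by (\ref{chi pure}), since $\dim H^0(\widetilde M(j))=\nu\chi_1(h;j)$.

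(2) For $a\gg0$, the module $M=\Gamma_{>a}(\cF)$ has table $\sum_{y\in Y}\alpha_y\pi^{(a,y)}$, by (\ref{sections}). This is an expansion along a chain, so its coefficients are rational by Theorem \ref{main}.

(3) The sheaf $\cF$ has an associated subvariety of dimension $t$ if and only if $\Ext^{n-t-1}_S(M,S)$ has dimension $t+1$. By local duality, this means that $\dim H^{t+1}_\m(M)_j$ is not $o(|j|^t)$ as $j\to-\infty$. That is the case if some $y\in Y$ has $t$ terms, and by Lemma \ref{growth} only then.
\end{proof}

\end{document}
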